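\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\lin}{span}

\begin{document}

\title[A hereditarily indecomposable Lipschitz universal space]{Lipschitz embeddings of metric spaces into a hereditarily indecomposable space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a hereditarily indecomposable Banach space $Z$ with separable dual into which every separable metric space Lipschitz embeds with constant $2+\epsilon$, for every $\epsilon>0$. The number $2$ cannot be lowered. Moreover $Z$ is Lipschitz isomorphic to $Z\oplus c_0$, and to $Z\oplus V$ for every superreflexive space $V$ with an unconditional basis. Thus the converse of Aharoni's theorem fails for Asplund spaces, and a Lipschitz universal space need not contain an unconditional basic sequence. We also obtain $\ell_q$-saturated examples, and a Lipschitz universal isomorphic predual of $\ell_1$ with no copy of $c_0$.
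\end{abstract}

\maketitle

\section{Introduction}

Aharoni's theorem of 1974 \cite{Aharoni} says that the Banach space $c_0$ is \emph{Lipschitz universal}: for each separable metric space $(M,d)$ there are a constant $\lambda$ and a map $f:M\to c_0$ with
$$ d(x,y)\le \|f(x)-f(y)\|\le \lambda d(x,y)\qquad x,y\in M.$$
We then say that $M$ $\lambda$-embeds. Aharoni's constant was reduced by Assouad \cite{Assouad} and Pelant \cite{Pelant}, and Kalton and Lancien \cite{KL} showed that the best value is $2$. By James' distortion theorem, any Banach space containing $c_0$ is therefore universal with constant $2+\epsilon$.

Whether these are the only Lipschitz universal Banach spaces was a long-standing problem (see \cite[Problem 2]{Kalton} and \cite[Problem 13]{DLT}), and several rigidity theorems suggested that they might be. The bidual of a universal space contains $c_0$ \cite{HM}. A Banach space containing $c_0$ isometrically contains it linearly \cite{GK}. A Banach space Lipschitz isomorphic to a subspace of $c_0$ embeds linearly into $c_0$ \cite{GKL}. Recently, however, OpenAI produced separable Banach spaces which are Lipschitz isomorphic but not isomorphic \cite{OAI1} (see also \cite{Tanaka}), and then a separable space $E$ with no copy of $c_0$ which is Lipschitz isomorphic to $E\oplus c_0$, and hence universal \cite{OAI2}. For coarse Lipschitz embeddings, Sar{\i} \cite{Sari} had shown that even a separable dual space can contain $c_0$.

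The theorem of \cite{OAI2} excludes a single subspace, and one would like to know what a universal space does have to contain. If it does not contain $c_0$, must it contain $\ell_1$, or at least have a non-separable dual? Must it contain some classical sequence space, or an unconditional basic sequence? Does the absence of $c_0$ affect the best constant? Our main result (Theorem \ref{main}) answers all these questions negatively with one example. We build a space $Z$ with separable dual which is hereditarily indecomposable in the sense of Gowers and Maurey \cite{GM}: no subspace of $Z$ is the direct sum of two infinite-dimensional subspaces. For every $\epsilon>0$ the space $c_0$ $(1+\epsilon)$-embeds into $Z$, so every separable metric space $(2+\epsilon)$-embeds, and neither $1+\epsilon$ nor $2$ can be improved. Furthermore $Z$ is Lipschitz isomorphic to $Z\oplus V$ whenever $V$ has an unconditional basis which is $p$-convex for some $p>1$. This covers $c_0$, the spaces $\ell_p$ and $L_p$ for $1<p<\infty$, and all superreflexive spaces with an unconditional basis.

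The proof rests on a factorization theorem, proved in Section 2. We show that a Lipschitz map whose coordinates are suitably localized can be enlarged so that its difference quotients generate a \emph{thin} convex set. Interpolation, in the form developed by Davis, Figiel, Johnson and Pe{\l}czy\'nski \cite{DFJP}, Neidinger \cite{Neidinger} and Argyros and Felouzis \cite{AF}, then factors the map through a hereditarily indecomposable space. We apply this to almost isometric embeddings of $c_0$ in Section 3 and to a nonlinear shift in Section 4. Several ideas are taken from \cite{OAI2}: the shift with slowly varying weights and the use of Brouwer's theorem (there for $V=c_0$), the absorption criterion of Lemma \ref{absorb}, and the idea of separating the supports of test functions by local and tail cut-offs. We prove everything that we use from that paper. The thinness theorem, the almost isometric embeddings and the shift for general $V$ are the new ingredients.

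In the last section we vary the construction to get spaces saturated with $\ell_q$ or with $c_0$, and an isomorphic predual of $\ell_1$.

\section{Thin sets and Lipschitz maps}

All Banach spaces are real and all subspaces are closed. We write $B_X$ for the closed unit ball of $X$ and $\Lip(f)$ for the Lipschitz constant of $f$. A bounded closed absolutely convex set $W\subset X$ \emph{almost absorbs} a set $A$ if for each $\epsilon>0$ there is $\lambda$ with $A\subset\lambda W+\epsilon B_X$. It is \emph{thin} if it does not almost absorb the unit ball of any infinite-dimensional subspace of $X$.

Let $1<p<\infty$ and $1/p+1/p'=1$. By a \emph{$p$-convex sequence space} we mean a Banach space with a normalized $1$-unconditional basis $(e_\gamma)_{\gamma\in\Gamma}$, where $\Gamma$ is countably infinite, such that
$$\big\|(|x|^p+|y|^p)^{1/p}\big\|^p\le\|x\|^p+\|y\|^p$$
for all $x,y$. Disjointly supported vectors then satisfy an upper $p$-estimate with constant one, so the basis is shrinking and the dual is separable. We denote by $P_A$ the coordinate projection associated with $A\subset\Gamma$.

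\begin{Lem}\label{glue}
Let $h_1,\dots,h_N$ be $L$-Lipschitz functions on a convex subset $B$ of a normed space. Suppose that $h_k$ is locally constant on $B\setminus A_k$, where $A_1,\dots,A_N$ are pairwise disjoint closed subsets of $B$. Then $\Lip(h_1+\dots+h_N)\le L$.
\end{Lem}

\begin{proof}
Each point has a neighborhood on which all the $h_k$, with at most one exception, are constant. So the sum is locally $L$-Lipschitz, and $B$ is convex.
\end{proof}

\begin{Lem}\label{spread}
Let $(u_k)$ be a sequence in the unit ball of a $p$-convex sequence space, with pairwise disjoint finite supports and $\inf\|u_k\|>0$. There is $c>0$ with the following property. For every $\eta>0$ and every $k_0$ there are a vector $u\in\lin\{u_k:k\ge k_0\}$ with $\|u\|\le1$, a functional $f$ supported in $\supp u$, and a positive measure $\nu$ on $\supp u$ of total mass between $c$ and $1$, such that
$$ f(P_Au)=\nu(A),\qquad \|fP_A\|\le\nu(A)^{1/p'},\qquad \nu(\supp u_k)\le\eta$$
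for every set $A$ of indices and every $k$.
\end{Lem}

\begin{proof}
By $p$-convexity, $a\mapsto\||a|^{1/p}\|^p$ is a lattice norm on the finitely supported vectors. Call a finitely supported family $g=(g_\gamma)\ge0$ admissible if $\sum g_\gamma|y_\gamma|^p\le\|y\|^p$ for all $y$. By the Hahn--Banach theorem, every finitely supported $y$ has an admissible $g$, supported in $\supp y$, for which equality holds. Given $u$ with $\|u\|\le 1$ and an admissible $g$, put
$$\nu(A)=\sum_{\gamma\in A}g_\gamma|u_\gamma|^p,\qquad f=\sum_\gamma g_\gamma|u_\gamma|^{p-1}\sgn(u_\gamma)e_\gamma^*.$$
Then $f(P_Au)=\nu(A)\le\|P_Au\|^p$, and H\"older's inequality gives $\|fP_A\|\le\nu(A)^{1/p'}$.

Let $M=\sup_N\|u_1+\dots+u_N\|$ and let $y$ be the sum of the $u_k$ with $k_0\le k<k_0+N$. If $M=\infty$, take $u=y/\|y\|$ and $g$ giving equality for $u$. Then $\nu$ has mass one and $\nu(\supp u_k)\le\|y\|^{-p}$, which tends to $0$ as $N\to\infty$. If $M<\infty$, take $u=y/M$ and let $g$ be the average of $N$ admissible families giving equality for these $N$ vectors $u_k$, each supported in the corresponding $\supp u_k$. Then $\nu$ has mass at least $(\inf\|u_k\|/M)^p$ and $\nu(\supp u_k)\le1/N$.
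\end{proof}

We now describe the maps to be factored. Let $B$ be the unit ball of a Banach space $D$. A \emph{frame} on $B$ is a sequence $(\xi_i)_{i\ge1}$ of $1$-Lipschitz functions $B\to[-1,1]$, together with a sequence $(\tau_m)_{m\ge1}$ of its members which decreases pointwise to $0$. We put
$$\pi_j=(\xi_1,\dots,\xi_j),\qquad d_j(x,y)=\|\pi_jx-\pi_jy\|_\infty,\qquad d_0=0.$$
A function on $B$ is \emph{cylindrical} if it has the form $h\circ\pi_j$ with $h$ continuous on $[-1,1]^j$. The support of a function is the closure of the set where it does not vanish.

Let $U$ be a $p$-convex sequence space. We call a map $F=(F_\gamma)_{\gamma\in\Gamma}:B\to U$ \emph{localized} if its coordinates are cylindrical, and there are numbers $s_j>0$ $(j\ge0)$ and, for each $\gamma$, a pair of non-negative integers $(j(\gamma),m(\gamma))$, its \emph{type}, such that:
\begin{enumerate}
\item[(L1)] only finitely many $\gamma$ have any given type;
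\item[(L2)] if $j=j(\gamma)$, then $\supp F_\gamma$ has $d_j$-diameter at most $6\cdot2^{-j}$;
\item[(L3)] if $m(\gamma)\ge1$, then $\tau_{m(\gamma)}\ge s_{j(\gamma)}$ on $\supp F_\gamma$.
\end{enumerate}
The $s_j$ may be decreased, so we always assume that $s_{j+1}\le s_j/3$.

For $j\ge1$ let $N_j=[-1,1]^j\cap2^{-j}\mathbb Z^j$. For $\omega\in N_j$ and $t\in[-1,1]^j$ put
$$\varphi_{j,\omega}(t)=\prod_{i=1}^j(1-2^j|t_i-\omega_i|)_+.$$
These functions are $j2^j$-Lipschitz for the supremum norm, $\sum_\omega\varphi_{j,\omega}=1$, and $\varphi_{j,\omega}(t)=0$ unless $\|t-\omega\|_\infty<2^{-j}$.

Fix a localized $3$-Lipschitz map $F:B\to U$ with $F(0)=0$. We are going to adjoin to each of its coordinates a family of cut-off copies. Enumerate $\Gamma$ as $(\gamma_n)_{n\ge1}$ and let $\epsilon_{\gamma_n}=2^{-n}$. Let $\kappa_j$ be $0$ on $[0,s_j]$, $1$ on $[2s_j,\infty)$ and affine in between, and let $\theta_j=(1+s_j^{-1}+j2^j)^{-1}$.

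We define bounded functions $H_\sigma$ on $B$ in stages. Each index $\sigma$ has a stage, a type and a \emph{root} in $\Gamma$. At stage $n$ we first introduce the index $\gamma_n$, with $H_{\gamma_n}=F_{\gamma_n}$; it keeps its type and is its own root. Next, for each index $\sigma$ of stage less than $n$, with root $\gamma$, we introduce one new index with root $\gamma$ for each of the following functions.
\begin{enumerate}
\item[(a)] The \emph{local copies} of $H_\sigma$, of type $(n,0)$, are
$$\max\big(-\epsilon_\gamma T_\omega,\ \min(H_\sigma-a,\ \epsilon_\gamma T_\omega)\big),\qquad T_\omega=(3\cdot2^{-n}-\|\pi_n-\omega\|_\infty)_+.$$
Here $\omega\in N_n$, and $a$ runs through a finite $\epsilon_\gamma2^{-n}$-net of the range of $H_\sigma$.
\item[(b)] The \emph{tail copies} of $H_\sigma$, of type $(j,n)$, are
$$\theta_j\,H_\sigma\cdot(\kappa_j\circ\tau_n)\cdot(\varphi_{j,\omega}\circ\pi_j),\qquad 1\le j\le n,\quad\omega\in N_j.$$
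\end{enumerate}
Each stage is finite. Let $\Lambda$ be the set of all indices and $\Lambda_\gamma$ the set of those with root $\gamma$. Let
$$X=\Big(\sum_{\gamma\in\Gamma}c_0(\Lambda_\gamma)\Big)_U$$
be the space of families $x_\gamma\in c_0(\Lambda_\gamma)$ for which $\sum\|x_\gamma\|e_\gamma$ converges in $U$, with the norm of this sum. It is a $p$-convex sequence space indexed by $\Lambda$.

We shall use one feature of this norm. Let $f=\sum_{\sigma\in A}f_\sigma e_\sigma^*$ be a finitely supported functional and let $\sigma\mapsto\sigma'$ be a map from $A$ to $\Lambda$ which preserves roots. The operator $x\mapsto\sum_{\sigma\in A}x(\sigma')e_\sigma$ is a contraction, and hence
\begin{equation}\label{move}
\Big\|\sum_{\sigma\in A}f_\sigma e^*_{\sigma'}\Big\|\le\|f\|.
\end{equation}

\begin{Lem}\label{H}
$H=(H_\sigma)_{\sigma\in\Lambda}$ is a localized $11$-Lipschitz map from $B$ to $X$. Restriction to $\Gamma$ is a contraction $X\to U$ which takes $H$ to $F$.
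\end{Lem}

\begin{proof}
Put $E_\gamma=|F_\gamma|+\epsilon_\gamma$. We claim that for $\sigma\in\Lambda_\gamma$ we have $|H_\sigma|\le E_\gamma$ and
$$|H_\sigma(x)-H_\sigma(y)|\le\Delta_\gamma:=|F_\gamma(x)-F_\gamma(y)|+(E_\gamma(x)+E_\gamma(y))\|x-y\|.$$
This is clear for $\sigma=\gamma$, and it passes from a function to its copies. Indeed a local copy of stage $n\ge2$ is bounded by $3\cdot2^{-n}\epsilon_\gamma$, and its increment is at most $\max(\Delta_\gamma,\epsilon_\gamma\|x-y\|)=\Delta_\gamma$. A tail copy is obtained on multiplying by $\theta_j$ and by a function with values in $[0,1]$ and Lipschitz constant at most $s_j^{-1}+j2^j$.

Fix $x$ and $\gamma$. A tail copy of type $(j,n)$ is at most $2^{-j}E_\gamma(x)$ in modulus at $x$, and vanishes there once $\tau_n(x)\le s_j$. Together with the bound for local copies, this shows that $(H_\sigma(x))_{\sigma\in\Lambda_\gamma}\in c_0(\Lambda_\gamma)$. Since $\sum E_\gamma(x)e_\gamma$ is an element of $U$ of norm at most $4$, we get $H(x)\in X$ and $\Lip(H)\le 3+4+4$. The remaining assertions are immediate from the definitions, with the same numbers $s_j$.
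\end{proof}

The next proposition is the heart of the paper.

\begin{Prop}\label{thin}
The closed absolutely convex hull $W$ of the quotients
$$\frac{H(x)-H(y)}{\|x-y\|}\qquad x,y\in B,\ x\ne y$$
is a thin subset of $X$.
\end{Prop}

\begin{proof}
Suppose that $W$ almost absorbs $B_Y$, where $Y$ is an infinite-dimensional subspace. In each of two cases we shall choose unit vectors $z_k$ with finite supports $S_k$ and $\sum_k\operatorname{dist}(z_k,Y)<\infty$, and integers $n_0<n_1<\cdots$, so that
\begin{equation}\label{stages}
\text{every $\sigma\in S_k$ has stage strictly between $n_{k-1}$ and $n_k$.}
\end{equation}
Let $Y_{k_0}=\lin\{z_k:k\ge k_0\}$. Since the coefficients of a vector of $Y_{k_0}$ are bounded by its norm, for every $\epsilon>0$ there are $\lambda$ and $k_0$ with
\begin{equation}\label{abs}
z\in\lambda W+\epsilon B_X\qquad z\in Y_{k_0},\ \|z\|\le1.
\end{equation}
We shall find $c_1,C>0$ such that, for all large $k_0$ and all $\eta>0$, there are $z\in Y_{k_0}$ and $b\in X^*$ with
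\begin{equation}\label{goal}
\|z\|\le C,\qquad\|b\|\le C,\qquad b(z)\ge c_1,\qquad\Lip(b\circ H)\le 11C\eta^{1/p'}.
\end{equation}
As $\sup_W|b|=\Lip(b\circ H)$, \eqref{abs} and \eqref{goal} give $c_1\le C^2(11\lambda\eta^{1/p'}+\epsilon)$. This is absurd if we choose first $\epsilon$ and then $\eta$ small.

Let $Q_j$ be the coordinate projection associated with $\{\sigma:j(\sigma)\le j\}$.

\medskip\noindent\emph{Case 1: some $Q_j$ is not strictly singular on $Y$.} Passing to a subspace, we may assume that $\|Q_jy\|\ge2\alpha\|y\|$ for $y\in Y$, where $0<\alpha\le1/2$. Put $n_0=j+1$. By a gliding hump argument, choose $z_k$ and $n_k$ satisfying \eqref{stages}, with $\operatorname{dist}(z_k,Y)<\alpha4^{-k}$, and such that $m(\sigma)\ge n_{k-1}$ whenever $\sigma\in S_k$ and $j(\sigma)\le j$. This is possible because, by (L1), only finitely many indices have to be avoided at each step. Then $\|Q_jz\|\ge\alpha\|z\|$ for $z\in Y_1$.

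Apply Lemma \ref{spread} to $u_k=Q_jz_k$. We get $u=Q_jz$ with $z\in Y_{k_0}$ and $\|z\|\le1/\alpha$, and a functional $f$ with $\|f\|\le 1$ and $f(z)=f(u)\ge c$. The functionals $f_k=fP_{S_k}$ have norm at most $\eta^{1/p'}$, and only finitely many are non-zero. By (L3), $f_k\circ H$ vanishes outside $\{\tau_{n_{k-1}}\ge s_j\}$.

For $\sigma\in S_k$ and $\omega\in N_{j+1}$, let $\sigma_\omega$ be the index of the tail copy of $H_\sigma$ made at stage $n_k$ with parameters $(j+1,\omega)$. Put
$$b_k=f_k-\theta_{j+1}^{-1}\sum_{\omega\in N_{j+1}}\sum_{\sigma\in S_k}f_\sigma e^*_{\sigma_\omega},\qquad b=\sum_kb_k,$$
and let $C=\alpha^{-1}+\theta_{j+1}^{-1}|N_{j+1}|$. By \eqref{move}, $\|b\|\le C$ and $\|b_k\|\le C\eta^{1/p'}$. By \eqref{stages} no $\sigma_\omega$ lies in the support of $z$, so $b(z)=f(z)\ge c$. Finally
$$b_k\circ H=(f_k\circ H)\cdot(1-\kappa_{j+1}\circ\tau_{n_k})$$
vanishes outside the closed set
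$$A_k=\{\tau_{n_{k-1}}\ge s_j\}\cap\{\tau_{n_k}\le2s_{j+1}\}.$$
These sets are pairwise disjoint, because $(\tau_m)$ is decreasing and $2s_{j+1}<s_j$. Lemma \ref{glue} now gives \eqref{goal}.

\medskip\noindent\emph{Case 2: every $Q_j$ is strictly singular on $Y$.} Put $n_0=1$ and $j_1=2$. Given $n_{k-1}$ and $j_k$, we can choose $z_k$ with $\operatorname{dist}(z_k,Y)<2^{-k}$ and $Q_{j_k}z_k=0$, and then $n_k\ge j_k$, so that \eqref{stages} holds. Since the $H_\sigma$ are cylindrical, we can next choose $j_{k+1}>n_k$ so large that $d_{j_{k+1}}(x,y)<7\cdot2^{-j_{k+1}}$ implies
\begin{equation}\label{uc}
d_{n_k}(x,y)\le2^{-n_k-1}\quad\text{and}\quad|H_\sigma(x)-H_\sigma(y)|\le\epsilon_\gamma2^{-n_k-1}
\end{equation}
for every $\sigma\in S_k$, where $\gamma$ is the root of $\sigma$.

Let $c$ be given by Lemma \ref{spread} for $u_k=z_k$. Fix $\lambda$ such that \eqref{abs} holds with $\epsilon=c/2$ for all large $k_0$. For such $k_0$ and for $\eta>0$, the lemma provides $z\in Y_{k_0}$, $f$ and $\nu$. Since $f(z)\ge c$ and $\|f\|\le1$, we have $\sup_W|f|\ge c/(2\lambda)$. Hence there are $x\ne x'$ in $B$ such that $w=(H(x)-H(x'))/\|x-x'\|$ satisfies $|f(w)|\ge c/(3\lambda)$. Write $A(x)=\{\sigma:H_\sigma(x)\ne0\}$. The vector $w$ is supported in $A(x)\cup A(x')$ and $\|w\|\le11$, so
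$$\frac c{3\lambda}\le11\big(\nu(A(x))^{1/p'}+\nu(A(x'))^{1/p'}\big).$$
We may thus assume that $\nu(A(x))\ge c_1:=(c/(66\lambda))^{p'}$. Replace $f$ by $fP_{A(x)}$. Then $f(z)\ge c_1$, $\|f\|\le1$, and $f_k=fP_{S_k}$ has norm at most $\eta^{1/p'}$.

Consider the sets
$$M_k=\{y:d_{j_k}(x,y)\le6\cdot2^{-j_k}\}\ \subset\ O_k=\{y:d_{j_k}(x,y)<7\cdot2^{-j_k}\}.$$
The $M_k$ are closed, and the $O_k$ are open and decreasing. Let $\sigma\in S_k\cap A(x)$ have root $\gamma$. By (L2), $H_\sigma$ vanishes outside $M_k$. Let $\sigma'$ be the index of a local copy of $H_\sigma$, made at stage $n_k$, whose parameters satisfy
$$\|\omega-\pi_{n_k}x\|_\infty\le2^{-n_k},\qquad|a-H_\sigma(x)|\le\epsilon_\gamma2^{-n_k}.$$
If $H_{\sigma'}(y)\ne0$ then $d_{n_k}(x,y)\le4\cdot2^{-n_k}$, so $H_{\sigma'}$ also vanishes outside $M_k$. If $y\in O_{k+1}$, then \eqref{uc} gives
$$|H_\sigma(y)-a|\le\tfrac32\epsilon_\gamma2^{-n_k}\le\epsilon_\gamma T_\omega(y),$$
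so that $H_\sigma(y)-H_{\sigma'}(y)=a$.

Put $b_k=\sum_{\sigma\in S_k\cap A(x)}f_\sigma(e_\sigma^*-e_{\sigma'}^*)$ and $b=\sum b_k$. As before, $\|b\|\le2$, $\|b_k\|\le2\eta^{1/p'}$ and $b(z)=f(z)\ge c_1$. The function $b_k\circ H$ vanishes outside $M_k$ and is constant on $O_{k+1}$. It is therefore locally constant outside the closed set $A_k=M_k\setminus O_{k+1}$. These sets are pairwise disjoint, since $A_k\subset O_k\setminus O_{k+1}$. Lemma \ref{glue} gives \eqref{goal} with $C=2$.
\end{proof}

\begin{Lem}\label{union}
Let $W_l\subset X_l$ $(l\ge1)$ be uniformly bounded thin sets. Then the closed convex hull $W$ of $\bigcup W_l$ is thin in $X=(\sum X_l)_{c_0}$.
\end{Lem}

\begin{proof}
Suppose that $W$ almost absorbs $B_Y$, with $Y$ infinite-dimensional. The projection $X\to X_l$ maps $W$ into $W_l$, so it is strictly singular on $Y$. Hence there are unit vectors $z_k$, supported on disjoint finite sets $I_k$ of indices $l$, with $\sum\operatorname{dist}(z_k,Y)<1/4$. Since $\|z_1+\dots+z_N\|=1$, there is $\lambda$, independent of $N$, such that $\|z_1+\dots+z_N-\lambda w\|\le1/2$ for some $w\in W$. Then $\lambda\|w|_{I_k}\|\ge1/2$ for $k\le N$. But $\sum_k\|w|_{I_k}\|$ is bounded on $W$, which is a contradiction for large $N$.
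\end{proof}

We need the following theorem of Argyros and Felouzis \cite{AF} (see also \cite{AR}). \emph{For every sequence $(X_n)$ of separable Banach spaces there is a Banach space $\mathfrak X$ which has isometric copies of the $X_n$ as a shrinking Schauder decomposition, and in which every block sequence with respect to this decomposition spans a hereditarily indecomposable space.}

If $F$ is defined on $B_D$ and $F(0)=0$, we write $\widetilde F(x)=\|x\|F(x/\|x\|)$ for $x\in D\setminus\{0\}$, and $\widetilde F(0)=0$. We recall the inequality
\begin{equation}\label{radial}
\Big\|\frac x{\|x\|}-\frac{y}{\|y\|}\Big\|\le\frac{2\|x-y\|}{\max(\|x\|,\|y\|)}\qquad x,y\ne0.
\end{equation}

\begin{Thm}\label{factor}
For $l\ge1$ let $F_l:B_{D_l}\to U_l$ be a localized $3$-Lipschitz map into a $p_l$-convex sequence space, with $F_l(0)=0$. Then there are a Banach space $Z$ with separable dual, uniformly bounded linear operators $T_l:Z\to U_l$ and $3$-Lipschitz maps $K_l:D_l\to Z$ such that
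$$T_lK_l=\widetilde F_l,\qquad T_lK_{l'}=0\quad(l\ne l'),$$
and no subspace of $Z$ is the direct sum of two infinite-dimensional subspaces.
\end{Thm}

\begin{proof}
Let $H_l$, $X^{(l)}$ and $W_l$ be associated with $F_l$ as in Lemma \ref{H} and Proposition \ref{thin}. The space $X=(\sum X^{(l)})_{c_0}$ has separable dual, and by Lemma \ref{union} it contains a thin set $W$ containing all the $W_l$. Let $X_n$ be $X$ with the equivalent norm $\|\cdot\|_n$ given by the gauge of $2^nW+2^{-n}B_X$, and let $\mathfrak X$ be the Argyros--Felouzis sum of the $X_n$. Since the decomposition is shrinking, $\mathfrak X^*$ is separable. Let $Z$ be the subspace of $\mathfrak X$ consisting of the elements all of whose coordinates are equal, and let $Jz\in X$ be this common coordinate. Then $Z^*$ is separable and $J$ is bounded and injective.

If $w\in W$ then $\sum\|w\|_n\le1$, so $W\subset J(B_Z)$. On the other hand there is $C$ with $J(B_Z)\subset C(2^nW+2^{-n}B_X)$ for all $n$. Thus $W$ almost absorbs $J(B_Z)$, and as $W$ is thin, $J$ is strictly singular. On $Z$, the projection onto the first $N$ coordinates is dominated by a multiple of $J$, so it is strictly singular too. Given infinite-dimensional subspaces $Y_1,Y_2$ of $Z$, we can therefore choose unit vectors $z_k$, lying alternately in $Y_1$ and $Y_2$, which form a small perturbation of a block sequence of $\mathfrak X$. They span a hereditarily indecomposable space, so the unit spheres of $Y_1$ and $Y_2$ are at distance zero. This proves the last assertion.

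Let $G_l=H_l-H_l(0)$. If $\|x\|\ge\|y\|>0$, $s=x/\|x\|$ and $s'=y/\|y\|$, then by \eqref{radial}
$$\widetilde G_l(x)-\widetilde G_l(y)=(\|x\|-\|y\|)G_l(s)+\|y\|(G_l(s)-G_l(s'))\in3\|x-y\|W,$$
and $\widetilde G_l(x)\in\|x\|W$. So $K_l=J^{-1}\widetilde G_l$ is a $3$-Lipschitz map into $Z$. We take for $T_l$ the composition of $J$, the projection onto $X^{(l)}$, and the restriction map $X^{(l)}\to U_l$.
\end{proof}

\section{Lipschitz embeddings of $c_0$}

All our localized maps are built from the following weights, which adapt those of \cite{OAI2}. The idea is that a coordinate of size $r$ can afford to depend on the position at a resolution which improves slowly as $r\to0$. Let $N_0$ consist of one point and put
$$I_J=\{(j,\omega):0\le j\le J,\ \omega\in N_j\}\qquad J\ge1.$$
For $\eta>0$ let $\mu(r)=\eta/(1+\log(1/r))$ for $0<r\le1$, and $\mu(0)=0$.

\begin{Lem}\label{weights}
For each $\eta>0$ there are numbers $s_j>0$ and, for each $J\ge1$, continuous maps $v:[0,1]\times[-1,1]^J\to\ell_\infty(I_J)$ and $v^*:[0,1]\times[-1,1]^J\to\ell_1(I_J)$ with the following properties.
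\begin{enumerate}
\item[(i)] $\|v\|_\infty=\|v^*\|_1=\langle v^*,v\rangle=1$ at every point.
\item[(ii)] If $0\le r'-r\le\delta$ and $\|t-t'\|_\infty\le\delta$, then
$$r\|v(r,t)-v(r',t')\|_\infty\le3\mu(r)\delta,\qquad r\|v^*(r,t)-v^*(r',t')\|_1\le3\mu(r)\delta.$$
\item[(iii)] Suppose that $v_{j,\omega}(r,t)\ne0$. Then $|t_i-\omega_i|\le2\cdot2^{-j}$ for $i\le j$, and if $j\le J-2$ then $r\ge s_j$.
\end{enumerate}
\end{Lem}

\begin{proof}
For $j\ge1$ let $\psi_{j,\omega}(t)=\min(1,(2-2^j\max_{i\le j}|t_i-\omega_i|)_+)$, and regard $\varphi_{j,\omega}$ as a function of the first $j$ coordinates of $t$. For $j=0$ let both functions be $1$. Note that $\psi_{j,\omega}=1$ wherever $\varphi_{j,\omega}\ne0$. Let $L_j$ be a common Lipschitz constant for $(\varphi_{j,\omega})_\omega$ as a map into $\ell_1(N_j)$ and for $(\psi_{j,\omega})_\omega$ as a map into $\ell_\infty(N_j)$.

The function $\mu(r)/r$ decreases on $(0,1]$, tends to infinity at $0$, and is not integrable there. So we can choose $1>\rho_1>\rho_2>\cdots$ such that
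$$L_jr\le\mu(r)\quad(r\le\rho_j),\qquad\int_{\rho_{j+1}}^{\rho_j}\mu(r)\frac{dr}r\ge1.$$
Let $h$ be a non-increasing locally Lipschitz function on $(0,1]$ with $h=-1$ on $[\rho_1,1]$, $h(\rho_j)=j-2$ and $|h'(r)|\le\mu(r)/r$. Put $h_J=\min(h,J)$ and $h_J(0)=J$. Then $r|h_J(r)-h_J(r')|\le\mu(r)(r'-r)$ for $r\le r'$. For $a\in[-1,J]$ let
$$\alpha_j(a)=(1-|a_+-j|)_+,\qquad\beta_j(a)=\min(1,(2-|a-j|)_+).$$
We have $\sum_{j=0}^J\alpha_j=1$, and $\beta_j=1$ wherever $\alpha_j\ne0$. Define
$$v_{j,\omega}(r,t)=\beta_j(h_J(r))\psi_{j,\omega}(t),\qquad v^*_{j,\omega}(r,t)=\alpha_j(h_J(r))\varphi_{j,\omega}(t).$$
Then (i) holds. If $j\ge1$ and $\beta_j(h_J(r))\ne0$, then $r<\rho_j$ and so $L_jr\le\mu(r)$. Hence, after multiplication by $r$, changing $t$ to $t'$ costs at most $\mu(r)\delta$ in either norm. Changing $r$ to $r'$ then costs at most $2r|h_J(r)-h_J(r')|\le2\mu(r)\delta$. This proves (ii). Finally, if $j\le J-2$ and $\beta_j(h_J(r))\ne0$, then $r>0$ and $h(r)<j+2$. So (iii) holds with $s_j=\rho_{j+4}$.
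\end{proof}

\begin{Prop}\label{almost}
For $0<\eta<1/6$ there is a localized $3$-Lipschitz map $F:B_{c_0}\to c_0$ with $F(0)=0$ such that
$$(1-6\eta)\|x-y\|\le\|\widetilde F(x)-\widetilde F(y)\|\le(1+6\eta)\|x-y\|\qquad x,y\in c_0.$$
\end{Prop}

\begin{proof}
Take as a frame an enumeration of the coordinate functionals and of the functions $\tau_m(x)=\sup_{n\ge m}|x_n|$. Using Lemma \ref{weights} with $J=n$, put
$$v^n(s)=v(|s_n|,\pi_ns),\qquad F(s)=(s_nv^n(s))_{n\ge1}\in\Big(\sum\ell_\infty(I_n)\Big)_{c_0}=c_0.$$
The coordinates of $F$ are cylindrical. Give the coordinate $(n,j,\omega)$ the type $(j,n)$ if $j\le n-2$, and the type $(j,0)$ otherwise. Then (L1) is clear, and (L2) and (L3) follow from Lemma \ref{weights}(iii).

Let $s,s'\in B_{c_0}$, and suppose that $|s_n|\le|s_n'|$. By Lemma \ref{weights}(ii),
$$|s_n|\,\|v^n(s)-v^n(s')\|_\infty\le3\eta\|s-s'\|.$$
It follows that $\Lip(F)\le1+3\eta$. If $s=x/\|x\|$ and $s'=y/\|y\|$, the $n$th block of $\widetilde F(x)-\widetilde F(y)$ is
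$$(x_n-y_n)v^n(s')+x_n(v^n(s)-v^n(s')).$$
The first term has norm $|x_n-y_n|$, and by \eqref{radial} the second has norm at most $6\eta\|x-y\|$. The case $|s_n|\ge|s'_n|$ is symmetric, and we conclude by taking the supremum over $n$. When $y=0$ we simply have $\|\widetilde F(x)\|=\|x\|$.
\end{proof}

\begin{Thm}\label{universal}
Suppose that the sequence $(F_l)$ in Theorem \ref{factor} includes the maps of Proposition \ref{almost} for a sequence of values of $\eta$ tending to $0$. Then $Z$ has an equivalent norm such that, for every $\epsilon>0$, the space $c_0$ $(1+\epsilon)$-embeds into $Z$ and every separable metric space $(2+\epsilon)$-embeds into $Z$.
\end{Thm}

\begin{proof}
Put $|||z|||=\max(\frac13\|z\|,\sup_l\|T_lz\|)$. If $F_l$ is the map corresponding to $\eta$, then
$$\|\widetilde F_l(x)-\widetilde F_l(y)\|\le|||K_l(x)-K_l(y)|||\le\max\big(\|x-y\|,\|\widetilde F_l(x)-\widetilde F_l(y)\|\big).$$
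Thus $c_0$ embeds with constant $(1+6\eta)/(1-6\eta)$. The second assertion follows because every separable metric space $2$-embeds into $c_0$ \cite{KL}.
\end{proof}

\noindent\emph{Remark.} Under no equivalent norm can $c_0$ embed isometrically into $Z$, since it would then embed linearly \cite{GK}. Nor can $2$ be replaced by a smaller number. Proch\'azka and S\'anchez-Gonz\'alez \cite{PSG} found a countable metric space which embeds with constant less than $2$ only into Banach spaces containing $\ell_1$.

\section{Absorption of classical Banach spaces}

Let $V$ be a $p$-convex sequence space with basis $(e_n)_{n\ge1}$. Put
$$U=\Big(\sum_{i\ge1}\Big(\sum_{n\ge1}\ell_\infty(I_{i+n})\Big)_V\Big)_{c_0},\qquad D=V\oplus_\infty U,$$
and let $P:D\to U$ be the projection. The space $U$ is again a $p$-convex sequence space. An element $x\in D$ has rows $x^i$ $(i\ge0)$, with $x^0\in V$. Each row has blocks $x^{i,n}$, whose supremum norms we denote by $|x^{i,n}|$.

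Suppose that for each $i,n\ge1$ we are given $v^{i,n}\in\ell_\infty(I_{i+n})$ and $v^{*i,n}\in\ell_1(I_{i+n})$, both of norm one, with $\langle v^{*i,n},v^{i,n}\rangle=1$. Put $a_{0,n}=x^{0,n}$ and $a_{i,n}=\langle v^{*i,n},x^{i,n}\rangle$. The associated \emph{shift} $S:D\to U$ is given by
\begin{equation}\label{shift}
(Sx)^{i,n}=x^{i,n}+(a_{i-1,n}-a_{i,n})v^{i,n}.
\end{equation}
It is a linear isomorphism. Indeed, if $y\in U$ and $b_{i,n}=\langle v^{*i,n},y^{i,n}\rangle$, then $x=S^{-1}y$ is given by
\begin{equation}\label{inverse}
x^{0,n}=b_{1,n},\qquad x^{i,n}=y^{i,n}+(b_{i+1,n}-b_{i,n})v^{i,n}.
\end{equation}
These formulas show that $\|S-P\|\le2$, $\|S\|\le3$ and $\|S^{-1}\|\le3$.

We now let the shift depend on a point of $B=B_D$. For $i,n\ge1$ let $r_{i,n}(x)$ be the norm of the restriction of $x$ to the blocks $(i-1,n')$ and $(i,n')$ with $n'\ge n$. Let $\tau_m(x)$ be the norm of its restriction to the blocks $(i,n)$ with $i+n\ge m$. Then $\tau_m$ decreases pointwise to $0$, and $r_{i,n}\le\tau_{i+n-1}$. We take as a frame an enumeration of the coordinate functionals, the $r_{i,n}$ and the $\tau_m$. Choose $\eta>0$ with
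$$12e\,\eta\Big(\sum_{k\ge1}k^{-p}\Big)^{1/p}\le\frac1{24}.$$
For $s\in B$ let $S_s$ be the shift whose weights, given by Lemma \ref{weights} with $J=i+n$, are
$$v^{i,n}(s)=v(r_{i,n}(s),\pi_{i+n}s),\qquad v^{*i,n}(s)=v^*(r_{i,n}(s),\pi_{i+n}s).$$

\begin{Lem}\label{freeze}
For any $s,s'\in B$ there is a shift $S$ such that
$$\|S_xx-Sx\|\le\tfrac1{24}\|s-s'\|\qquad\text{for }x=s\text{ and }x=s'.$$
\end{Lem}

\begin{proof}
Let $\delta=\|s-s'\|$. In the block $(i,n)$, let $S$ use the weights of whichever of $s,s'$ has the larger value of $r_{i,n}$. Fix $x\in\{s,s'\}$ and put
$$\zeta_{i,n}=3\delta\,\mu(r_{i,n}(x))/r_{i,n}(x).$$
By Lemma \ref{weights}(ii), the weights of $S_x$ and $S$ in this block differ in norm by at most $\zeta_{i,n}$. The exception is the case $r_{i,n}(x)=0$; then $x^{i-1,n}$ and $x^{i,n}$ vanish, and we set $\zeta_{i,n}=0$. We also set $\zeta_{0,n}=0$. By \eqref{shift},
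\begin{equation}\label{error}
|(S_xx-Sx)^{i,n}|\le\zeta_{i,n}\big(|x^{i-1,n}|+2|x^{i,n}|\big)+\zeta_{i-1,n}|x^{i-1,n}|.
\end{equation}

Fix $i\ge1$ and $l\in\{i-1,i\}$. For $k\ge1$ let $G_k$ be the set of $n$ with $e^{-k}<r_{i,n}(x)\le e^{1-k}$. On $G_k$ we have $\zeta_{i,n}\le3\delta\eta e^k/k$, and the restriction of $x^l$ to $G_k$ has norm at most $e^{1-k}$. The upper $p$-estimate in $V$ gives
$$\Big\|\sum_n\zeta_{i,n}|x^{l,n}|e_n\Big\|_V\le3e\,\eta\delta\Big(\sum_{k\ge1}k^{-p}\Big)^{1/p}.$$
The right side of \eqref{error} is a sum of four terms of this kind, so every row of $S_xx-Sx$ has norm at most $\delta/24$.
\end{proof}

\begin{Prop}\label{hotel}
The map $F(s)=S_ss-Ps$ is a localized $3$-Lipschitz map from $B$ to $U$ with $F(0)=0$, and $g=P+\widetilde F$ is a Lipschitz isomorphism of $D$ onto $U$.
\end{Prop}

\begin{proof}
Lemma \ref{freeze} gives $\Lip(F)\le2+\frac1{12}$. By \eqref{shift}, the coordinate $(i,n,j,\omega)$ of $F$ is the product of $v^{i,n}_{j,\omega}$ and a cylindrical function. Give it the type $(j,i+n-1)$ if $j\le i+n-2$, and the type $(j,0)$ otherwise. Then (L1) is clear, while (L2) and (L3) follow from Lemma \ref{weights}(iii) and the inequality $r_{i,n}\le\tau_{i+n-1}$.

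For $x\ne0$ we have $g(x)=S_{x/\|x\|}x$. Given non-zero $x$ and $y$, let $S$ be the shift of Lemma \ref{freeze} for $s=x/\|x\|$ and $s'=y/\|y\|$. By \eqref{radial},
$$\|g(x)-g(y)-S(x-y)\|\le\tfrac1{24}(\|x\|+\|y\|)\|s-s'\|\le\tfrac16\|x-y\|.$$
Hence $\frac16\|x-y\|\le\|g(x)-g(y)\|\le4\|x-y\|$, and this is also true if $x$ or $y$ is $0$. In particular the range of $g$ is closed.

It remains to see that the range contains every finitely supported $y\ne0$ in $U$. By \eqref{inverse}, the vectors $S_s^{-1}y$ $(s\in B)$ lie in a fixed finite-dimensional subspace $D_0$ of $D$, are non-zero, and depend continuously on $s$. By Brouwer's theorem the map $s\mapsto S_s^{-1}y/\|S_s^{-1}y\|$ has a fixed point $s$ in $B\cap D_0$. Then $x=S_s^{-1}y$ satisfies $x/\|x\|=s$, and so $g(x)=y$.
\end{proof}

The following criterion comes from \cite{OAI2}.

\begin{Lem}\label{absorb}
Let $g:V\oplus U\to U$ be a Lipschitz isomorphism. Suppose that $Z$ is a Banach space, $T:Z\to U$ is bounded and linear, $K:V\oplus U\to Z$ is Lipschitz, and $TK(t,u)=g(t,u)-u$ for all $(t,u)$. Then $V\oplus Z$ is Lipschitz isomorphic to $Z$.
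\end{Lem}

\begin{proof}
The map $\Phi(t,z)=z+K(t,Tz)$ is Lipschitz and $T\Phi(t,z)=g(t,Tz)$. For $z'\in Z$ put $(t,u)=g^{-1}(Tz')$ and $\Psi(z')=(t,z'-K(t,u))$. Then $\Psi$ is Lipschitz and $\Psi\Phi$ is the identity. Since $T(z'-K(t,u))=u$, the map $\Phi\Psi$ is the identity too.
\end{proof}

We can now assemble the main theorem.

\begin{Thm}\label{main}
There is a hereditarily indecomposable Banach space $Z$ with separable dual which has the following properties.
\begin{enumerate}
\item[(i)] For every $\epsilon>0$, the space $c_0$ $(1+\epsilon)$-embeds into $Z$ and every separable metric space $(2+\epsilon)$-embeds into $Z$.
\item[(ii)] $Z$ is Lipschitz isomorphic to $Z\oplus V$ whenever $V$ has an unconditional basis which is $p$-convex for some $p>1$.
\end{enumerate}
\end{Thm}

\begin{proof}
By a theorem of Pe{\l}czy\'nski \cite{Pel}, there is a space $\mathcal U$ with a normalized $1$-unconditional basis such that every normalized unconditional basis is equivalent to one of its subsequences. Let $\mathcal U^{(p)}$ be its $p$-convexification, normed by $\||a|^p\|_{\mathcal U}^{1/p}$. Then $V_p=c_0(\mathcal U^{(p)})$ is a $p$-convex sequence space.

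Apply Theorem \ref{factor} to the countable family consisting of the maps of Proposition \ref{almost} for $\eta=1/k$ $(k\ge7)$, and the maps of Proposition \ref{hotel} for $V=c_0$ and for $V=V_{1+1/k}$ $(k\ge1)$. By Theorem \ref{universal}, the resulting space $Z$ satisfies (i) after renorming. In particular it is infinite-dimensional, and so hereditarily indecomposable. By Lemma \ref{absorb}, $Z$ is Lipschitz isomorphic to $Z\oplus V_p$ for each $p=1+1/k$.

Let $V$ be as in (ii). Its basis is $p$-convex for some $p=1+1/k$, and after renorming $V$ is a $p$-convex sequence space \cite[Section 1.d]{LT}. The basis of its $p$-concavification is equivalent to a subsequence of the basis of $\mathcal U$. Hence $V$ is isomorphic to a complemented subspace of $\mathcal U^{(p)}$, and $V_p\oplus V$ is isomorphic to $V_p$. Writing $\sim$ for Lipschitz isomorphism, we get
$$Z\sim Z\oplus V_p\sim Z\oplus V_p\oplus V\sim Z\oplus V.\qedhere$$
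\end{proof}

An unconditional basis of a space with non-trivial type is $p$-convex for some $p>1$ \cite[Section 1.f]{LT}. So (ii) applies to every superreflexive space with an unconditional basis, as well as to $c_0$.

\begin{Cor}
There are Lipschitz isomorphic Banach spaces with separable duals, one of which contains no unconditional basic sequence, while the other contains complemented copies of $c_0$ and $\ell_2$.
\end{Cor}

\section{Saturated spaces and preduals of $\ell_1$}

A Banach space is \emph{$E$-saturated} if each of its infinite-dimensional subspaces contains a copy of $E$.

\begin{Thm}\label{saturated}
Let $E$ be $c_0$, or $\ell_q$ with $1<q<\infty$. There is an $E$-saturated Banach space with separable dual which has properties {\rm(i)} and {\rm(ii)} of Theorem \ref{main}.
\end{Thm}

\begin{proof}
In the proof of Theorem \ref{factor} take $\mathfrak X=(\sum X_n)_E$. The decomposition is still shrinking. Every infinite-dimensional subspace of $Z$ contains a small perturbation of a normalized block sequence of $\mathfrak X$, and such a sequence is equivalent to the canonical basis of $E$. The rest of the argument is unchanged.
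\end{proof}

Thus there is a continuum of pairwise totally incomparable Lipschitz universal spaces with separable duals, and neither $\ell_q$-saturation nor $c_0$-saturation is a Lipschitz invariant.

\begin{Cor}
There is a Banach space $Y$ whose dual is isomorphic to $\ell_1$ and which contains no copy of $c_0$, such that $Y$ is Lipschitz isomorphic to $Y\oplus c_0$. In particular $Y$ is Lipschitz universal.
\end{Cor}

\begin{proof}
Freeman, Odell and Schlumprecht \cite{FOS} proved that a space with separable dual and no copy of $c_0$ embeds into a space $Y$ with no copy of $c_0$ whose dual is isomorphic to $\ell_1$. Apply this to the space $Z$ of Theorem \ref{main}. For $V=c_0$, the space $U$ of Section 4 is isometric to $c_0$. By Sobczyk's theorem the corresponding operator $T_l:Z\to U$ extends to $Y$, and Lemma \ref{absorb} applies to $Y$.
\end{proof}

\noindent\emph{Remark.} We do not know whether a space containing neither $c_0$ nor $\ell_1$ can be universal with constant exactly $2$. Also, the Lipschitz isomorphic spaces $Z$ and $Z\oplus V$ have the subspace $Z$ in common. We do not know whether two Lipschitz isomorphic separable Banach spaces can be totally incomparable.

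\begin{thebibliography}{99}

\bibitem{Aharoni} I. Aharoni, \emph{Every separable metric space is Lipschitz equivalent to a subset of $c_0^+$}, Israel J. Math. \textbf{19} (1974), 284--291.

\bibitem{AF} S. A. Argyros and V. Felouzis, \emph{Interpolating hereditarily indecomposable Banach spaces}, J. Amer. Math. Soc. \textbf{13} (2000), 243--294.

\bibitem{AR} S. A. Argyros and Th. Raikoftsalis, \emph{The cofinal property of the reflexive indecomposable Banach spaces}, Ann. Inst. Fourier \textbf{62} (2012), 1--45.

\bibitem{Assouad} P. Assouad, \emph{Remarques sur un article de Israel Aharoni sur les prolongements lipschitziens dans $c_0$}, Israel J. Math. \textbf{31} (1978), 97--100.

\bibitem{DFJP} W. J. Davis, T. Figiel, W. B. Johnson and A. Pe{\l}czy\'nski, \emph{Factoring weakly compact operators}, J. Funct. Anal. \textbf{17} (1974), 311--327.

\bibitem{DLT} P. Dodos, J. Lopez-Abad and S. Todorcevic, \emph{Banach spaces and Ramsey theory: some open problems}, arXiv:1006.2668.

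\bibitem{FOS} D. Freeman, E. Odell and Th. Schlumprecht, \emph{The universality of $\ell_1$ as a dual space}, Math. Ann. \textbf{351} (2011), 149--186.

\bibitem{GK} G. Godefroy and N. J. Kalton, \emph{Lipschitz-free Banach spaces}, Studia Math. \textbf{159} (2003), 121--141.

\bibitem{GKL} G. Godefroy, N. J. Kalton and G. Lancien, \emph{Subspaces of $c_0(\mathbb N)$ and Lipschitz isomorphisms}, Geom. Funct. Anal. \textbf{10} (2000), 798--820.

\bibitem{GM} W. T. Gowers and B. Maurey, \emph{The unconditional basic sequence problem}, J. Amer. Math. Soc. \textbf{6} (1993), 851--874.

\bibitem{HM} S. Heinrich and P. Mankiewicz, \emph{Applications of ultrapowers to the uniform and Lipschitz classification of Banach spaces}, Studia Math. \textbf{73} (1982), 225--251.

\bibitem{Kalton} N. J. Kalton, \emph{The nonlinear geometry of Banach spaces}, Rev. Mat. Complut. \textbf{21} (2008), 7--60.

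\bibitem{KL} N. J. Kalton and G. Lancien, \emph{Best constants for Lipschitz embeddings of metric spaces into $c_0$}, Fund. Math. \textbf{199} (2008), 249--272.

\bibitem{LT} J. Lindenstrauss and L. Tzafriri, \emph{Classical Banach spaces II}, Springer-Verlag, Berlin, 1979.

\bibitem{Neidinger} R. D. Neidinger, \emph{Factoring operators through hereditarily-$\ell^p$ spaces}, Banach spaces (Columbia, Mo., 1984), Lecture Notes in Math. 1166, Springer-Verlag, Berlin, 1985, 116--128.

\bibitem{OAI1} OpenAI, \emph{Lipschitz equivalent separable Banach spaces need not be linearly isomorphic}, preprint, September 2026, github.com/openai/math.

\bibitem{OAI2} OpenAI, \emph{Bi-Lipschitz absorption of $c_0$ without a linear copy of $c_0$}, preprint, September 2026, github.com/openai/math.

\bibitem{Pelant} J. Pelant, \emph{Embeddings into $c_0$}, Topology Appl. \textbf{57} (1994), 259--269.

\bibitem{Pel} A. Pe{\l}czy\'nski, \emph{Universal bases}, Studia Math. \textbf{32} (1969), 247--268.

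\bibitem{PSG} A. Proch\'azka and L. S\'anchez-Gonz\'alez, \emph{Low distortion embeddings into Asplund Banach spaces}, arXiv:1311.4584.

\bibitem{Sari} B. Sar{\i}, \emph{A coarse-Lipschitz embedding of $c_0$ into a separable dual Banach space}, arXiv:2608.04117.

\bibitem{Tanaka} R. Tanaka, \emph{Nonisomorphic separable Banach spaces at Lipschitz distance one}, arXiv:2611.06493.

\end{thebibliography}

\end{document}
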